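\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ff}{\mathbf f}
\newcommand{\uu}{\mathbf u}
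\newcommand{\YY}{\mathbf Y}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sym}{sym}

\title[Viscous fluids and nonlinear shells with inertia]{The three-dimensional Navier--Stokes--Koiter problem with shell inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a three-dimensional viscous incompressible fluid bounded by a nonlinear elastic shell. The shell has mass, has no damping of its own, and moves in all three directions. Its energy is a general function of its two fundamental forms, with Koiter's energy as the main example. We prove local well-posedness for sufficiently regular compatible data whenever the second variation of the energy is elliptic at the initial position. This removes the two restrictions, no inertia and small thickness, in the three-dimensional theorem of Cheng and Shkoller. For a periodic layer under an arbitrarily curved shell we also prove that small data give global solutions which converge to equilibrium exponentially fast. The proof combines the second variation at the current state with a Piola transform that keeps its anisotropic energy space fixed in time.
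\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a viscous fluid whose boundary is a thin elastic shell. The fluid adheres to the shell, and the shell responds to the fluid stress through its inertia and its resistance to stretching and bending. We first describe the elastic energies, and then turn to the equations and to what is known about them.

\subsection{Shell energies}

Let $\Gamma$ be a compact oriented surface and let $\eta:\Gamma\to\R^3$ be an immersion with unit normal $\nu$. Its fundamental forms are
\[
g_{\alpha\beta}=\partial_\alpha\eta\cdot\partial_\beta\eta,\qquad b_{\alpha\beta}=\nu\cdot\partial_{\alpha\beta}\eta .
\]
They determine $\eta$ up to a rigid motion, which leads to frame-indifferent energies of the form
\begin{equation}\label{energy}
\W(\eta)=\int_\Gamma W(x,g,b)\,dS .
\end{equation}
The classical model of this type is due to Koiter \cite{Ko}; see Ciarlet \cite{Ci} for the mathematical theory. Such energies are used for arterial walls, capsules and other compliant containers. Their Euler--Lagrange operator $\delta\W$ is quasilinear and of mixed order: four in the direction of $\nu$, and two in the tangential directions. The splitting between the two depends on the unknown.

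\subsection{Examples of shell energies}

\textbf{Koiter energy:} For a shell of thickness $\varepsilon>0$ with natural forms $g_*,b_*$ and positive definite elasticity tensor $\mathbb A$,
\[
W=\frac{\varepsilon}{8}\,\mathbb A(g-g_*):(g-g_*)+\frac{\varepsilon^3}{24}\,\mathbb A(b-b_*):(b-b_*).
\]

\textbf{Modified Koiter energy:} A variant discussed in \cite{Ci} replaces $b$ by $(\det g/\det g_*)^{1/2}\,b$ in the second term.

\textbf{Other constitutive laws:} One may replace the quadratic expressions by any smooth function of $(x,g,b)$ that has a nondegenerate minimum at $(g_*,b_*)$.

\subsection{Fluid equations}

We treat two kinds of smooth reference domain $\Omega$.
\begin{itemize}
\item A bounded connected domain in $\R^3$ with $\partial\Omega=\Gamma\sqcup\Gamma_0$. The shell $\Gamma$ is a nonempty union of boundary components, and the rigid wall $\Gamma_0$ may be empty.
\item A \emph{periodic layer} $\{\varphi_-(x_1,x_2)<x_3<\varphi_+(x_1,x_2)\}\subset\T^2\times\R$, where $\T^2=\R^2/\mathbb Z^2$. Here $\Gamma$ is the top, $\Gamma_0$ is the bottom, and displacements are periodic.
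\end{itemize}
Let $\eta(t,\cdot)$ be the flow map, let $\D u=\nabla u+\nabla u^T$, and let $j$ be the surface Jacobian of $\eta$. With viscosity $\mu>0$, shell density $\rho\ge0$, and loads $f,f_\Gamma$, the equations are
\begin{equation}\label{euler}
\begin{cases}
\partial_tu+u\cdot\nabla u-\mu\Delta u+\nabla p=f\circ\eta^{-1},\quad \dv u=0&\text{in }\eta(t,\Omega),\\
\partial_t\eta=u\circ\eta&\text{in }\overline\Omega,\\
\rho\,\partial_t^2\eta+\delta\W(\eta)=-j\,\big((\mu\D u-pI)\circ\eta\big)\nu+f_\Gamma&\text{on }\Gamma,\\
u=0&\text{on }\Gamma_0 .
\end{cases}
\end{equation}
Without loads, regular solutions satisfy
\[
\frac{d}{dt}\left(\frac12\int_{\eta(t,\Omega)}|u|^2+\frac\rho2\int_\Gamma|\partial_t\eta|^2+\W(\eta)\right)+\frac\mu2\int_{\eta(t,\Omega)}|\D u|^2=0 .
\]
In particular, the fluid is the only source of dissipation.

The closest result to ours is that of Cheng--Shkoller \cite{CS}, which followed the work of Cheng--Coutand--Shkoller \cite{CCS} on biofluid shells. They proved local existence and uniqueness for \eqref{euler} with the Koiter energy. For a planar fluid they allow shell inertia. In three dimensions they neglect it, and they require the thickness to be small compared with the viscosity.

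Later work retains the inertia but simplifies the shell. Muha--\v{C}ani\'c \cite{MC} and Lengeler--R\r{u}\v{z}i\v{c}ka \cite{LR} constructed weak solutions for linear shells moving in a prescribed direction. Muha--Schwarzacher \cite{MS} did so for the nonlinear Koiter energy, again with a prescribed direction. Kampschulte--Schwarzacher--Sperone \cite{KSS} allowed all directions, for an energy that controls higher derivatives of every component. Maity--Raymond--Roy \cite{MRR} obtained strong solutions for a damped shell.

The theory of strong solutions without damping is recent. Breit--Mensah--Schwarzacher--Su \cite{BMSS} proved local well-posedness in three dimensions for a linear shell with scalar displacement. Bukal--Kukavica--Li--Muha \cite{BKLM} proved a priori exponential decay for small solutions of a fluid--plate model. For a linear beam and a planar fluid, Schwarzacher--Su \cite{SS} and Liu \cite{Liu} treated large data. When the boundary is a massless graph with a nonlinear bending energy, Remond-Tiedrez--Tice \cite{RT} proved global existence and exponential decay near equilibrium.

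We know of no existence or uniqueness theorem for the three-dimensional problem \eqref{euler} with the Koiter energy and $\rho>0$, and of no stability theorem for any $\rho$. Our goal is to provide them.

\section{Main result}

\subsection{Reformulation in a fixed domain}

We use Lagrangian coordinates. Let $N$ be the outer unit normal of $\Omega$, let $q=p\circ\eta$, and set
\begin{gather*}
F=\nabla\eta,\qquad J=\det F,\qquad A=\cof F=JF^{-T},\\
\D^\eta w=\nabla w\,F^{-1}+F^{-T}\nabla w^T,\qquad \Pi=(\mu\D^\eta\dot\eta-qI)A,
\end{gather*}
where a dot denotes $\partial_t$. Define
\[
\cP(\eta,q)=\Big(\ddot\eta-\dv\Pi,\ \ \dot J,\ \ \big(\rho\ddot\eta+\delta\W(\eta)+\Pi N\big)\big|_\Gamma\Big).
\]
As long as $\eta(t)$ is an embedding, \eqref{euler} is equivalent to
\begin{equation}\label{main}
\cP(\eta,q)=(f,0,f_\Gamma),\qquad \eta=\id\ \text{on }\Gamma_0,\qquad(\eta,\dot\eta)|_{t=0}=(\eta_0,v_0).
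\end{equation}
We always assume that $\det\nabla\eta_0=1$, that $\dv(A_0^Tv_0)=0$ with $A_0=\cof\nabla\eta_0$, and that $\eta_0=\id$ and $v_0=0$ on $\Gamma_0$.

\subsection{Assumptions on the energy density and the data}\label{sec:assume}

The density $W$ is smooth on the set where $g>0$. We write $\delta^2_\eta\W$ for the second variation of $\W$ at $\eta$.

\begin{definition}
Let $\eta\in C^3(\overline\Omega)$ be an orientation preserving embedding.
\begin{enumerate}
\item It is \emph{admissible} if there are $c,C>0$ such that, for all smooth $\xi:\Gamma\to\R^3$,
\begin{equation}\label{garding}
\delta_\eta^2\W(\xi,\xi)\ge c\left(\|\xi\|_{H^1(\Gamma)}^2+\|\xi\cdot\nu\|_{H^2(\Gamma)}^2\right)-C\|\xi\|_{L^2(\Gamma)}^2 .
\end{equation}
\item It is \emph{relaxed} if it is smooth and, at each point of $\Gamma$, the gradient of $W$ in $(g,b)$ vanishes and its Hessian in $(g,b)$ is positive definite.
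\end{enumerate}
\end{definition}

Inequality \eqref{garding} plays the role of the Legendre--Hadamard condition in elastodynamics. Admissibility is an open condition in $C^3$, and relaxed configurations are admissible (Lemmas \ref{lem:structure} and \ref{lem:relaxed}). In each of the examples above, the natural shape is relaxed, whatever its geometry and thickness.

Regular solutions require compatibility conditions. Differentiating \eqref{main} at $t=0$ shows that $a_j=\partial_t^{j+2}\eta(0)$ and $q_j=\partial_t^jq(0)$ satisfy
\begin{equation}\label{jets}
\begin{gathered}
a_j+A_0\nabla q_j=R_j^1,\qquad\dv(A_0^Ta_j)=R_j^2\quad\text{in }\Omega,\\
\rho a_j-q_jA_0N=R_j^3\quad\text{on }\Gamma,\qquad a_j=0\quad\text{on }\Gamma_0 .
\end{gathered}
\end{equation}
The right sides are smooth functions of finitely many derivatives of the data and of $(a_i,q_i)$ with $i<j$.

Eliminate $a_j$ and take the scalar product of the boundary conditions with $A_0N$. This gives an equation for $\dv(A_0^TA_0\nabla q_j)$, with conormal data on $\Gamma_0$ and with
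\[
\rho\,N\cdot A_0^TA_0\nabla q_j+|A_0N|^2q_j
\]
prescribed on $\Gamma$. This elliptic problem is uniquely solvable. Hence each $(a_j,q_j)$ depends continuously on the data, with a finite loss of derivatives. The \emph{$j$th compatibility condition} requires that the remaining, tangential, parts of the boundary conditions in \eqref{jets} hold.

\subsection{Statement of the main result}

In both theorems $\mu>0$ and $\rho\geq0$ are arbitrary.

\begin{theorem}[Local well-posedness]\label{thm:local}
There is an integer $m_0$ such that for every $m\ge m_0$ there are integers $k,K$ with the following property. Suppose that $(\eta_0,v_0,f,f_\Gamma)$ is of class $C^K$, that the compatibility conditions hold for $j\le k$, and that $\eta_0$ is admissible. Then there are $T>0$ and a solution
\[
(\eta,q)\in C^m([0,T]\times\overline\Omega)
\]
of \eqref{main} such that every $\eta(t)$ is admissible. It is the only solution of class $C^{m_0}$. The same $T$ serves for all such data in a $C^K$ neighborhood, and the solution depends continuously on them in $C^m$. Smooth data satisfying all the compatibility conditions give a smooth local solution.
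\end{theorem}

\begin{theorem}[Global well-posedness and decay]\label{thm:global}
Let $\Omega$ be a periodic layer and suppose that $\id$ is relaxed. There is $\lambda>0$ such that for every $m\ge m_0$ there are integers $k,K$ with the following property. For every $\delta>0$ there is $\epsilon>0$ such that, if the compatibility conditions hold for $j\le k$ and
\[
\|\eta_0-\id\|_{C^K}+\|v_0\|_{C^K}+\|e^{\lambda t}f\|_{H^K(\R_+\times\Omega)}+\|e^{\lambda t}f_\Gamma\|_{H^K(\R_+\times\Gamma)}\le\epsilon,
\]
then \eqref{main} has a unique solution of class $C^m$ on $[0,\infty)$. It converges to a map $\eta_\infty$ whose restriction to $\Gamma$ is a horizontal translation, and
\[
\|\eta_\infty-\id\|_{C^m}+\sup_{t\ge0}e^{\lambda t}\Big(\|\eta(t)-\eta_\infty\|_{C^m}+\|\dot\eta(t)\|_{C^m}+\|q(t)\|_{C^m}\Big)\le\delta .
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:local} puts no restriction on the size of the velocity or the loads. Theorem \ref{thm:global} does not require the shell to be flat or nearly flat. The integers $m_0,k,K$ are large and we do not compute them; when $\rho=0$ and the shell is thin, \cite{CS} needs less regular data. We also do not study the long-time behavior of a free closed shell, which can rotate forever.
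\end{remark}

\section{Discussion}

\subsection{The second variation as an energy}

We start from the key idea of \cite{RT}. When a problem with a nonlinear surface energy is differentiated, one should not treat it as a perturbation of its linearization at equilibrium, because the error is too singular for the viscosity to absorb. One should instead keep the second variation $\delta^2_\eta\W$ \emph{at the current state} and use it as the higher-order energy. The derivatives to use are those compatible with the boundary conditions, namely temporal and tangential ones. The remaining derivatives are then recovered from the equations.

\subsection{Difficulties}

\subsubsection{A moving energy space}
In \cite{RT} every second variation is a bounded form on the same space $H^2$. Here $\delta^2_\eta\W$ controls two derivatives of $\xi\cdot\nu$ but only one derivative of the other components, and $\nu$ moves. The energy spaces at two nearby times are therefore different, and $\partial_t(\delta^2_\eta\W)$ is bounded on neither. The energy identity of \cite{RT} does not close as it stands.

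We resolve this by writing variations in the form
\begin{equation}\label{piola}
\xi=Py,\qquad P=F/J .
\end{equation}
This Piola transform is a standard way to preserve incompressibility in moving domains \cite{IW,Be,LR}. Our observation is that it also freezes the energy space of the shell, since $\xi\cdot\nu$ is a scalar multiple of $y\cdot N$. In the variable $y$, all the second variations \emph{and all their time derivatives} are bounded forms on one Hilbert space.

\subsubsection{Commutators}
A derivative falling on the coefficients of $\delta^2_\eta\W$ produces a fourth-order term, which the viscous dissipation does not control. We integrate these terms by parts in time. Each tangential derivative is then paid for with a time derivative, and this permits an induction on the number of tangential derivatives. No comparison between the viscosity and the thickness is needed.

\subsubsection{Loss of derivatives}
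The transform \eqref{piola} costs regularity of the coefficients. We therefore prove tame estimates for the linearized problem and conclude by Nash--Moser iteration. Three devices are borrowed from Lindblad's work on the free boundary Euler equations \cite{L1,L2}: this overall scheme, the use of Lie derivatives along tangential fields, and the reduction to functions that vanish to infinite order at $t=0$.

\subsection{Strategy of the proof}

Section \ref{sec:notation} fixes the function spaces. Section \ref{sec:apriori} inverts the linearized operator, on finite intervals and on the half-line. We prove an energy estimate, then tangential estimates, and then recover the normal derivatives. Section \ref{sec:proof} proves the two theorems. Appendix \ref{app:A} contains the properties of the second variation, and Appendix \ref{app:B} contains the iteration and other general tools.

\section{Notation}\label{sec:notation}

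\subsection{Energy spaces}

Let $\nabla_\Gamma$ be the covariant derivative on $\Gamma$, applied to each Cartesian component. We write
\[
\cJ y=\big(y,\nabla_\Gamma y,\nabla_\Gamma^2(y\cdot N)\big),\qquad\|y\|_\V=\|\cJ y\|_{L^2(\Gamma)},\qquad|y|_\rho^2=\|y\|^2_{L^2(\Omega)}+\rho\|y\|_{L^2(\Gamma)}^2,
\]
and let $\V$ be the corresponding Hilbert space of fields on $\Gamma$. We set
\[
V=\{y\in H^1(\Omega;\R^3):\ y|_\Gamma\in\V,\ y|_{\Gamma_0}=0\},\qquad V_0=\{y\in V:\dv y=0\}.
\]
Unless another domain is indicated, $H^1$ means $H^1(\Omega)$.

\subsection{States and graded spaces}

We treat two cases together. In \emph{Case L} the time interval is $I=[0,T]$ and $\lambda=0$. In \emph{Case G} we are in the setting of Theorem \ref{thm:global}, $I=[0,\infty)$, and $\lambda>0$ is chosen in Lemma \ref{lem:energy}. For a function on $I\times\Omega$ or $I\times\Gamma$ we put
\[
\|w\|_n=\|e^{\lambda t}(w,\nabla w)\|_{H^n},
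\]
where $H^n$ is the space-time Sobolev space. A function is \emph{flat} if it vanishes to infinite order at $t=0$.

Let $\cY$ be the space of smooth flat triples $\ff=(f,f_0,f_\Gamma)$ with all norms $\|\ff\|_n$ finite. Let $\cX$ be the space of smooth flat pairs $\Xi=(\xi,\pi)$ with $\xi=0$ on $\Gamma_0$ and all norms
\[
\|\Xi\|_n=\|\dot\xi\|_n+\|\pi\|_n
\]
finite. In Case G we also require the limit $\xi(\infty)$ to be constant on $\Gamma$.

A \emph{state} is a smooth pair $U=(\eta,q)$, with $\eta=\id$ on $\Gamma_0$, for which all the quantities
\[
\|U\|_n=\|\eta(0)-\id\|_{H^{n+1}}+\|\dot\eta\|_n+\|q\|_n
\]
are finite. In Case G we also require $\eta(\infty)-\id$ to be constant on $\Gamma$.

The letter $\ell$ denotes a fixed integer, which we enlarge finitely many times. States are subject to the following standing assumption.
\begin{itemize}
\item In Case L, $\|U\|_\ell\le M$, and all $\eta(t)$ lie in a small $C^3$ ball around a fixed admissible configuration.
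\item In Case G, $\|U\|_\ell$ is sufficiently small.
\end{itemize}
Implicit constants may depend on $n$, $M$, $T$, $\lambda$, the ball and the physical parameters, but not otherwise on $U$.

\subsection{Coefficients}

A \emph{coefficient} is a smooth function of $x$ and of finitely many derivatives of $U$. It is \emph{transient} if it is a sum of terms each having a factor that is $\dot\eta$, $q$, or a derivative of these. The time derivative of any coefficient is transient. The Sobolev and Moser inequalities give
\begin{equation}\label{coef}
\|\mathsf c\|_{C^{i+1}}\lesssim1+\|U\|_{i+\ell},\qquad
\Big\|e^{\lambda t}\sup_x\sum_{i'\le i+1}|D_{t,x}^{i'}\mathsf c'|\Big\|_{L^2(I)\cap L^\infty(I)}\lesssim\|U\|_{i+\ell}
\end{equation}
for a coefficient $\mathsf c$ and a transient coefficient $\mathsf c'$.

We write $\omega(t)$ for a bound, uniform in $x$, on a fixed finite list of transient coefficients. Thus $e^{\lambda t}\omega\in L^2\cap L^\infty$ and $\omega\in L^1$. In Case G these norms are small.

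Given $\ff\in\cY$, set
\[
\cT_n=\|\ff\|_{n+\ell}+\|U\|_{n+\ell}\|\ff\|_\ell .
\]
Interpolation gives $(1+\|U\|_{i+\ell})\cT_{n-i}\lesssim\cT_n$ for $0\le i\le n$. By induction on $n$, any sequence $X_n$ then satisfies the implication
\begin{equation}\label{recursion}
X_n\lesssim\cT_n+\sum_{i=1}^n(1+\|U\|_{i+\ell})X_{n-i}\ \text{ for all }n\ge0\quad\Longrightarrow\quad X_n\lesssim\cT_n .
\end{equation}

In Case G every term of $\cP(U)$ has a decaying factor. For $\delta\W(\eta)$ this holds because it is a function of tangential derivatives of $\eta-\id$ that vanishes at zero, and these derivatives tend to zero as $t\to\infty$. Hence in both cases $\Xi\mapsto\cP(U+\Xi)-\cP(U)$ maps into $\cY$. This map and its first two derivatives obey the usual Moser estimates, with a fixed loss of derivatives.

\section{A priori estimates}\label{sec:apriori}

This section is devoted to the following result.

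\begin{theorem}[The linearized problem]\label{thm:linear}
Let $U$ be a state as in Section \ref{sec:notation}. Then $D\cP(U):\cX\to\cY$ is bijective, and $\|D\cP(U)^{-1}\ff\|_n\lesssim\cT_n$ for all $n\ge0$.
\end{theorem}

We first rewrite the equation $D\cP(U)(\xi,\pi)=\ff$. The variation of $\Pi$ is
\[
\mu(\D^\eta\dot\xi)A-\pi A+\mathsf C\nabla\xi,
\]
where $\mathsf C$ is linear in $(\nabla\dot\eta,q)$ and hence transient. Put $\xi=Py$ and test with $Pz$, where $z\in V$. By Lemma \ref{lem:structure} the problem becomes
\begin{equation}\label{weak}
\cB(y,z)-\int_\Omega\pi\dv z=G(z),\qquad\partial_t\dv y=f_0,
\end{equation}
where $G(z)=\int_\Omega f\cdot Pz+\int_\Gamma f_\Gamma\cdot Pz$ and
\[
\cB(y,z)=\fm(\ddot y,z)+\fd(\dot y,z)+\fk(y,z)+\fr(y,z).
\]
With $(y,z)_\rho$ denoting the inner product of $|\cdot|_\rho$, the forms are
\begin{align*}
\fm(y,z)&=(Py,Pz)_\rho,\qquad\qquad\fk(y,z)=\delta^2_\eta\W(Py,Pz),\\
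\fd(y,z)&=\frac\mu2\int_\Omega J\,\D^\eta(Py):\D^\eta(Pz)+2(\dot Py,Pz)_\rho,\\
\fr(y,z)&=(\ddot Py,Pz)_\rho+\int_\Omega\left(\frac\mu2J\,\D^\eta(\dot Py):\D^\eta(Pz)+\mathsf C\nabla(Py):\nabla(Pz)\right).
\end{align*}
Smooth solutions of \eqref{weak} solve the linearized equations classically.

These forms are of three \emph{types}.
\begin{itemize}
\item The form $\fm$ has order zero and is bounded for $|\cdot|_\rho$.
\item The forms $\fd$ and $\fr$ have order one in $\Omega$ and order zero on $\Gamma$, so they are bounded on $H^1$. The coefficients of $\fr$ are transient.
\item By Lemma \ref{lem:structure}, $\fk(y,z)=\int_\Gamma\mathsf K\,\cJ y\cdot\cJ z$ for a symmetric coefficient $\mathsf K$.
\end{itemize}
Korn's inequality and admissibility give
\begin{equation}\label{coercive}
\fd(y,y)\ge c\|y\|_{H^1}^2-C|y|_\rho^2,\qquad\fk(y,y)\ge c\|y\|_\V^2-C\|y\|_{L^2(\Gamma)}^2 .
\end{equation}
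In Case G the first inequality holds on $V$ with $C=0$, because $y$ vanishes on $\Gamma_0$.

\subsection{Energy-dissipation estimates}

In Case G we must account for the horizontal translations, which cost no energy. Let $h=h(y)$ be the horizontal part of the mean of $Py$ over $\Gamma$, and set
\[
\hat y=y|_\Gamma-P^{-1}h\quad\text{in Case G},\qquad\hat y=y|_\Gamma\quad\text{in Case L}.
\]
Translation invariance of $\W$ gives $\fk(P^{-1}a,\cdot)=0$ for every constant vector $a$. Thus $\fk(y,\cdot)=\fk(\hat y,\cdot)$. In Case G, Lemma \ref{lem:relaxed} gives
\begin{equation}\label{coerciveG}
\int_\Gamma\hat y\cdot N=0\quad\text{and}\quad\fk(\hat y,\hat y)\ge c\|\hat y\|_\V^2\qquad\text{for }y\in V_0 .
\end{equation}

\begin{lemma}\label{lem:energy}
In Case G fix $\lambda>0$ sufficiently small. Let $y$, $G_1$ and $G_2$ be flat and smooth in time, with values in $V_0$, $(H^1)^*$ and $\V^*$ respectively. Suppose that
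\[
\cB(y,z)=G_1(z)+G_2(z|_\Gamma)\qquad\text{for all }z\in V_0,
\]
and set $\gamma=\|G_1\|_{(H^1)^*}+\|G_2\|_{\V^*}+\|\dot G_2\|_{\V^*}$. Then for all $t\in I$,
\begin{equation}\label{base}
e^{2\lambda t}\big(|\dot y|_\rho^2+\|\hat y\|_\V^2\big)+\int_0^te^{2\lambda s}\big(\|\dot y\|_{H^1}^2+\|\hat y\|_\V^2\big)\,ds\lesssim\int_0^te^{2\lambda s}\gamma^2\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta=\dot y|_\Gamma-\partial_t\hat y$. This vanishes in Case L and equals $P^{-1}\dot h+\partial_t(P^{-1})h$ in Case G. In both cases,
\begin{equation}\label{theta}
\|\vartheta\|_\V\lesssim\|\dot y\|_{H^1}+\omega\|y\|_{H^1},\qquad|\fk(\hat y,\vartheta)|\lesssim\omega\|y\|_{H^1}\|\hat y\|_\V .
\end{equation}
Set $E=\frac12\fm(\dot y,\dot y)+\frac12\fk(\hat y,\hat y)-G_2(\hat y)$. Taking $z=\dot y$ gives
\begin{equation}\label{identity}
\begin{split}
\dot E+\fd(\dot y,\dot y)={}&\tfrac12\dot\fm(\dot y,\dot y)+\tfrac12\dot\fk(\hat y,\hat y)-\fk(\hat y,\vartheta)-\fr(y,\dot y)\\
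&+G_1(\dot y)-\dot G_2(\hat y)+G_2(\vartheta).
\end{split}
\end{equation}
By Lemma \ref{lem:structure}, $|\dot\fk(\hat y,\hat y)|\lesssim\omega\|\hat y\|_\V^2$. This is where the transform \eqref{piola} is essential. We also record that
\[
e^{2\lambda t}\|G_2(t)\|_{\V^*}^2\lesssim\int_0^te^{2\lambda s}\gamma^2\,ds .
\]

\emph{Case L.} By \eqref{coercive} and \eqref{identity},
\[
\dot E+c\|\dot y\|_{H^1}^2\lesssim|\dot y|_\rho^2+\|y\|_\V^2+\|y\|_{H^1}^2+\gamma^2 .
\]
Moreover, for every $\delta>0$,
\[
\|y(t)\|_{H^1}^2\le T\int_0^t\|\dot y\|_{H^1}^2,\qquad\|y(t)\|_{L^2(\Gamma)}^2\le\delta\int_0^t\|\dot y\|_{H^1}^2+C_\delta\int_0^t\|y\|_\V^2 .
\]
We integrate in time and use the second inequality in \eqref{coercive} to bound $E$ from below. Gronwall's inequality for $|\dot y|_\rho^2+\|y\|_\V^2+\int_0^t\|\dot y\|_{H^1}^2$ then gives \eqref{base}.

\emph{Case G.} We transfer dissipation from the fluid to the shell with the test function $z=\cR(0,\hat y)\in V_0$, where $\cR$ is the lifting of Section \ref{sec:lift}. This is allowed by \eqref{coerciveG}, and
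\[
\|z\|_{H^1}\lesssim\|\hat y\|_\V,\qquad\|\dot z\|_{H^1}\lesssim\|\dot y\|_{H^1}+\omega\|y\|_{H^1}.
\]
Since $\fk(y,z)=\fk(\hat y,\hat y)$, we obtain
\[
\frac d{dt}\fm(\dot y,z)+c\|\hat y\|_\V^2\lesssim\|\dot y\|_{H^1}^2+\gamma^2+\omega^2\|y\|_{H^1}^2 .
\]
Let $\tilde E=E+\delta\,\fm(\dot y,z)$ with $\delta$ small, and let $X^2=\|\dot y\|_{H^1}^2+\|\hat y\|_\V^2$. If $\sup\omega$ is small, then \eqref{theta} and \eqref{identity} yield
\begin{gather*}
\frac{d\tilde E}{dt}+c_1X^2\le C_1\big(\gamma^2+\omega^2\|y\|_{H^1}^2\big),\\
c_1\big(|\dot y|_\rho^2+\|\hat y\|_\V^2\big)-C_1\|G_2\|_{\V^*}^2\le\tilde E\le C_1(X^2+\gamma^2).
\end{gather*}
The constants $c_1,C_1$ do not depend on $\lambda$. We fix $\lambda\le c_1/(4C_1)$, multiply by $e^{2\lambda t}$ and integrate. By Cauchy--Schwarz,
\[
\int_0^te^{2\lambda s}\omega^2\|y\|_{H^1}^2\,ds\le\frac1{2\lambda}\|e^{\lambda s}\omega\|_{L^2}^2\int_0^te^{2\lambda s}X^2\,ds .
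\]
This term is absorbed once $\|U\|_\ell$ is small.
\end{proof}

\subsection{Tangential estimates}

Extend $N$ to a smooth field on $\overline\Omega$ with $|N|\le1$. The fields
\[
Z_i=e_i-N_iN,\qquad i=1,2,3,
\]
are tangent to $\partial\Omega$. They span its tangent planes, and they span $\R^3$ wherever $|N|<1$.

Let $\Phi_s$ be the flow of one of these fields $Z$. Define
\[
\Phi_s^*y=(\det\nabla\Phi_s)(\nabla\Phi_s)^{-1}y\circ\Phi_s,\qquad\mathcal L_Zy=\frac{d}{ds}\Big|_{s=0}\Phi_s^*y=Z\cdot\nabla y-y\cdot\nabla Z+(\dv Z)y .
\]
On $\partial\Omega$, the normal component $(\Phi_s^*y)\cdot N$ is a smooth scalar multiple of $(y\cdot N)\circ\Phi_s$. In $\Omega$ we have $\dv\Phi_s^*y=(\det\nabla\Phi_s)(\dv y)\circ\Phi_s$. Hence $\Phi_s^*$ preserves $V$ and $V_0$, and $\cJ\Phi_s^*y$ is a pointwise linear function of $(\cJ y)\circ\Phi_s$.

It follows by a change of variables that, for each of our four forms $\mathfrak b$, the form
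\[
\mathfrak b_s(y,z)=\mathfrak b(\Phi_{-s}^*y,\Phi_{-s}^*z)
\]
has the same type as $\mathfrak b$. So does $\mathfrak b^Z=\partial_s\mathfrak b_s|_{s=0}$, whose coefficients are linear in those of $\mathfrak b$ and their first spatial derivatives.

For $\beta=(j,\alpha)$, where $\alpha$ is a word in the fields $Z_i$, we write
\[
y^\beta=\partial_t^j\mathcal L_Z^\alpha y,\qquad\pi^\beta=\partial_t^j(Z\cdot\nabla)^\alpha\pi,\qquad|\beta|=j+|\alpha|.
\]
We denote by $\mathfrak b^\beta$ and $G^\beta$ the corresponding derivatives of the forms and of $G$.

\begin{lemma}\label{lem:tangential}
Let $\ff\in\cY$ with $f_0=0$. Then \eqref{weak} has a unique flat solution $(y,\pi)$ that is smooth in time with values in $V_0\times L^2(\Omega)$. Every $(y^\beta,\pi^\beta)$ has the same regularity. In Case G assume in addition that $y(t)|_\Gamma\to0$ in $L^2(\Gamma)$ as $t\to\infty$. Then
\[
\cN_n:=\sum_{|\beta|\le n}\Big(\|e^{\lambda t}\dot y^\beta\|_{L^2H^1}+\|e^{\lambda t}y^\beta\|_{L^2\V}\Big)\lesssim\cT_n,\qquad\sum_{|\beta|\le n}\|e^{\lambda t}\pi^\beta\|_{L^2L^2}\lesssim\cT_{n+1}.
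\]
\end{lemma}

\begin{proof}
\emph{Step 1: Existence.} It suffices to work on finite intervals, hence in Case L. Galerkin approximations in $V_0$ are flat and smooth in time. The proof of Lemma \ref{lem:energy} in Case L applies to their time derivatives, since it only tests with a further time derivative.

In the equation for $\partial_t^jy$, we put the commutators coming from $\fk$ into $G_2$ and the others into $G_1$. Then
\[
\gamma\lesssim|\partial_t^{j+1}y|_\rho+\|\partial_t^jy\|_\V+\text{terms controlled at earlier stages}.
\]
Gronwall's inequality bounds all time derivatives in $V_0$, uniformly in the approximation, and we pass to the limit. Uniqueness follows from \eqref{base}. This argument applies to any flat right side $G_1+G_2$ that is smooth in time.

The map $\dv:V\to L^2(\Omega)$ has a bounded right inverse (Section \ref{sec:lift}). Therefore there is a unique $\pi$ satisfying \eqref{weak}, and
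\begin{equation}\label{pressure}
\|\pi\|_{L^2}\lesssim\|\cB(y,\cdot)-G\|_{V^*}.
\end{equation}

\emph{Step 2: Differentiation.} The pair $(\Phi_s^*y,\pi\circ\Phi_s)$ solves \eqref{weak} with the forms $\mathfrak b_s$ and the right side $G\circ\Phi_{-s}^*$. Its difference quotients in $s$ therefore solve \eqref{weak} with the original forms, and with right sides that are bounded as in Step 1, uniformly in $s$. Hence $(\mathcal L_Zy,Z\cdot\nabla\pi)$ has the same regularity as $(y,\pi)$.

Iterating, we find for all $z\in V$ that
\begin{equation}\label{commuted}
\begin{split}
\cB(y^\beta,z)&-\int_\Omega\pi^\beta\dv z=G^\beta(z)\\
&-\sum\Big(\fm^{\sigma}(\ddot y^{\beta'},z)+\fd^{\sigma}(\dot y^{\beta'},z)+\fr^{\sigma}(y^{\beta'},z)+\fk^{\sigma}(y^{\beta'},z)\Big).
\end{split}
\end{equation}
The sum is the one given by the Leibniz rule. It runs over splittings of $\beta$ into $\sigma$ and $\beta'$, with $|\sigma|=i\ge1$ and $|\beta'|=|\beta|-i$.

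\emph{Step 3: Estimates.} In Case L, \eqref{base} gives $\cN_0\lesssim\cT_0$. In Case G we have
\[
\|y\|_\V\lesssim\|\hat y\|_\V+\|y\|_{L^2(\Gamma)}.
\]
Since $y|_\Gamma\to0$, integrating $\dot y$ from $t$ to $\infty$ gives $\|e^{\lambda t}y\|_{L^2L^2(\Gamma)}\lesssim\|e^{\lambda t}\dot y\|_{L^2H^1}$. So $\cN_0\lesssim\cT_0$ in this case as well.

Now let $|\beta|=n\ge1$, and assume that $\cN_{n-1}$ is finite. Then $\|e^{\lambda t}y^\beta\|_{L^2L^2(\Gamma)}\lesssim\cN_{n-1}$, so it suffices to estimate $\widehat{y^\beta}$ on the shell. We apply Lemma \ref{lem:energy} to \eqref{commuted}, with the terms $\fk^\sigma$ placed in $G_2$. The contributions to $\gamma$ are as follows.
\begin{itemize}
\item The term $G^\beta$ is bounded in $e^{-\lambda t}L^2$ by $\cT_n$.
\item The terms $\fd^\sigma$ and $\fr^\sigma$ are bounded in $e^{-\lambda t}L^2$ by $(1+\|U\|_{i+\ell})\cN_{n-i}$. For $\fr^\sigma$ we use \eqref{coef} and $\sup_t\|y^{\beta'}\|_{H^1}\lesssim\cN_{n-i}$.
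\item The terms $\fm^\sigma$ and $\fk^\sigma$ contribute
\[
\|\fm^\sigma\|\,|\ddot y^{\beta'}|_\rho+\|\fk^\sigma\|\,\|\dot y^{\beta'}\|_\V+\big(\|\fk^\sigma\|+\|\dot\fk^\sigma\|\big)\|y^{\beta'}\|_\V .
\]
The last summand is bounded by $(1+\|U\|_{i+\ell})\cN_{n-i}$. If $i\ge2$, the first two are bounded by $(1+\|U\|_{i-1+\ell})\cN_{n-(i-1)}$.
\end{itemize}

It remains to treat these first two summands when $i=1$. If $\sigma$ is a tangential derivative, then $\dot y^{\beta'}$ is a derivative of order $n$ containing fewer tangential derivatives than $y^\beta$. If $\sigma=\partial_t$, then $\dot y^{\beta'}=y^\beta$ and the coefficients are transient. The contribution in that case is at most
\[
C_n\,\omega\big(|\dot y^\beta|_\rho+\|y^\beta\|_\V\big).
\]
Since $\omega^2\in L^1(I)$, Gronwall's inequality applied to \eqref{base} removes this term. No smallness depending on $n$ is needed.

Induction on the number of tangential derivatives now shows that $\cN_n$ satisfies the hypothesis of \eqref{recursion}. Hence $\cN_n\lesssim\cT_n$. The pressure estimate follows from \eqref{pressure} applied to \eqref{commuted}, where $\ddot y^\beta$ costs one more derivative.
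\end{proof}

\subsection{Regularity gain}

\begin{lemma}\label{lem:normal}
Under the assumptions of Lemma \ref{lem:tangential}, $(y,\pi)$ is smooth. After enlarging $\ell$, we have $\|\dot y\|_n+\|\pi\|_n\lesssim\cT_n$.
\end{lemma}

\begin{proof}
Set $\uu=(\dot y,\nabla\dot y,\pi)$ and $\YY=(y,\nabla y)$. Let $\partial$ stand for any of $\partial_t$ and $Z_i\cdot\nabla$. We claim that, in the sense of distributions,
\begin{equation}\label{system}
\nabla\uu=\mathsf A\cdot(\uu,\partial\uu,f)+\mathsf B\cdot(\YY,\nabla\YY),
\end{equation}
where $\mathsf A$ is a coefficient and $\mathsf B$ is a transient coefficient.

Where $|N|\le2/3$ this is clear, because the $Z_i$ span $\R^3$. Where $|N|\ge1/3$ we use $\partial_i=Z_i\cdot\nabla+N_iN\cdot\nabla$. This reduces the claim to the two unknowns
\[
w=\nabla^2\dot y\,[N,N],\qquad\varpi=N\cdot\nabla\pi .
\]
The interior equation in \eqref{weak} and the identity $N\cdot\nabla\dv\dot y=0$ express
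\[
\mathsf Dw-\varpi N\qquad\text{and}\qquad N\cdot w
\]
in the form of the right side of \eqref{system}. Here $\mathsf D$ is the symmetric matrix given by
\[
\mathsf Da\cdot a=\frac\mu2J\,\big|Pa\otimes F^{-T}N+F^{-T}N\otimes Pa\big|^2\ge c|a|^2 .
\]
So we can solve for $(w,\varpi)$. A partition of unity gives \eqref{system}.

Let $M_n=\|e^{\lambda t}\uu\|_{H^n}$. We estimate the derivatives $\nabla^l\partial^\beta\uu$ with $l+|\beta|=n$ by induction on $n$ and then on $l$. The case $l=0$ follows from Lemma \ref{lem:tangential}, with $\ell$ increased by one.

For $l\ge1$, apply $\nabla^{l-1}\partial^\beta$ to \eqref{system}. This gives
\begin{equation}\label{volterra}
\nabla^l\partial^\beta\uu=\mathsf B'\cdot\nabla^l\partial^\beta\YY+\Theta,
\end{equation}
with $\mathsf B'$ transient. By \eqref{coef}, the norm $\|e^{\lambda t}\Theta\|_{L^2}$ is bounded by derivatives of order $n$ with smaller $l$, plus
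\[
C\Big(\cT_n+\sum_{i=1}^n(1+\|U\|_{i+\ell})M_{n-i}\Big).
\]
The time derivative of $\YY$ consists of components of $\uu$. Thus \eqref{volterra} contains a linear ordinary differential equation in $t$ for the distribution $\nabla^l\partial^\beta\YY$, with smooth coefficients and zero initial value. Duhamel's formula shows that this distribution is a square integrable function, locally in time. So is $\nabla^l\partial^\beta\uu$.

The function $\phi(t)=\|\nabla^l\partial^\beta\uu(t)\|_{L^2}$ then satisfies
\[
\phi(t)\le C\omega(t)\int_0^t\phi\,ds+\|\Theta(t)\|_{L^2}.
\]
Since $\omega\in L^1$ and $e^{\lambda t}\omega\in L^2$, Gronwall's inequality gives $\|e^{\lambda t}\phi\|_{L^2}\lesssim\|e^{\lambda t}\Theta\|_{L^2}$. Hence $M_n$ satisfies the hypothesis of \eqref{recursion}, and the lemma follows.
\end{proof}

\subsection{Synthesis}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Injectivity follows from \eqref{base} and \eqref{pressure}. For surjectivity we make two reductions.

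First we remove $f_0$. Let $\phi(t)=\int_0^tf_0\,ds$. Put $\psi=N/|\Gamma|$ in Case L and $\psi=P^{-1}e_3$ in Case G. Then $\int_\Gamma\psi\cdot N=1$, by \eqref{flux} in the second case. Define
\[
y^0=\cR\Big(\phi,\ \psi\int_\Omega\phi\Big).
\]
Then $(Py^0,0)\in\cX$ and $\partial_t\dv y^0=f_0$. Both $(Py^0,0)$ and its image under $D\cP(U)$ have $n$th norm $\lesssim\cT_n$, after enlarging $\ell$. Subtracting it, we may assume that $f_0=0$. In Case L, Lemmas \ref{lem:tangential} and \ref{lem:normal} now finish the proof.

In Case G let $y$ be the solution constructed in Lemma \ref{lem:tangential}. By \eqref{base}, $y(t)$ converges in $H^1$, and $h(y(t))$ tends to a horizontal vector $h_\infty$ with $|h_\infty|\lesssim\|\ff\|_\ell$. The trace $\hat y(t)$ converges as well. Its limit is zero because it is square integrable in time.

Let $\chi$ be a smooth flat function equal to $1$ for $t\ge1$. By \eqref{flux} we may define
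\[
y^1=\chi(t)\,\cR(0,P^{-1}h_\infty).
\]
Then $(Py^1,0)\in\cX$. Both it and its image under $D\cP(U)$ have $n$th norm $\lesssim(1+\|U\|_{n+\ell})|h_\infty|$. The difference $y-y^1$ is divergence free, and its trace on $\Gamma$ tends to zero. Lemmas \ref{lem:tangential} and \ref{lem:normal} therefore apply to it. Since $\dot\xi=P\dot y+\dot Py$ with $\dot P$ transient, the estimate for $(\xi,\pi)$ follows.
\end{proof}

\section{Well-posedness and decay}\label{sec:proof}

\subsection{Uniqueness}

\begin{prop}\label{prop:unique}
There is $m_0$ such that two solutions $U_1,U_2\in C^{m_0}([0,T]\times\overline\Omega)$ of \eqref{main} with the same data coincide, provided that every $\eta_1(t)$ is admissible.
\end{prop}

\begin{proof}
Let $t_*$ be the largest time up to which $(\eta_1,\dot\eta_1)=(\eta_2,\dot\eta_2)$, and suppose that $t_*<T$. The system \eqref{jets}, written at any time, determines its solution uniquely. Hence $\Xi=U_2-U_1$ vanishes on $[0,t_*]$, and it vanishes at $t_*$ to an order that tends to infinity with $m_0$. We take $t_*$ as the origin of time and extend $\Xi$ by zero to the past.

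Write $\|\cdot\|_{n,\tau}$ for the norms on the interval $(-\infty,\tau]$. Fix a short interval $[0,T']$ on which Case L applies to $U_1$. We claim that, uniformly for $\tau\le T'$,
\begin{equation}\label{causal}
\|\Xi\|_{0,\tau}\lesssim\|D\cP(U_1)\Xi\|_{\ell,\tau}.
\end{equation}
For a smooth state and smooth flat $\Xi$, extend $D\cP(U_1)\Xi$ beyond $\tau$ by a bounded extension operator and apply Theorem \ref{thm:linear} on $[0,T']$. The resulting solution equals $\Xi$ on $[0,\tau]$, by uniqueness for the linear problem. The general case follows by density if $m_0$ is large.

Since $\cP(U_1)=\cP(U_2)$, the quantity $D\cP(U_1)\Xi$ is quadratic in $\Xi$. So for a fixed $\ell'>\ell$, Taylor's formula and interpolation on the half-line give
\[
\|\Xi\|_{0,\tau}\lesssim\|\Xi\|_{\ell',\tau}^2\lesssim\|\Xi\|_{0,\tau}\|\Xi\|_{2\ell',\tau}.
\]
If $m_0$ is large, the last factor tends to zero with $\tau$. Thus $\Xi=0$ on $[0,\tau]$ for small $\tau$, which contradicts the choice of $t_*$.
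\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorems \ref{thm:local} and \ref{thm:global}]
Fix $m$. Choose $d\ge\ell+10$ so large that $\|\cdot\|_{3d}$ controls the $C^{m+1}$ norm. Let $n_1=n_1(d)$ be as in Lemma \ref{lem:NM}, and put $k=n_1+d+10$.

\emph{Step 1: An approximate solution.} Choose $K$ so large that the coefficients $(a_j,q_j)$, $j\le k$, of Section \ref{sec:assume} depend continuously in $C^{k+4}$ on data in the classes of the two theorems. Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Define $U^a=(\eta^a,q^a)$ by
\[
\eta^a=\id+\chi(t)\Big(\eta_0-\id+tv_0+\sum_{j\le k}\frac{t^{j+2}}{(j+2)!}a_j\Big),\qquad q^a=\chi(t)\sum_{j\le k}\frac{t^j}{j!}q_j .
\]
By compatibility, $\eta^a=\id$ on $\Gamma_0$, and the residual
\[
R=\cP(U^a)-(f,0,f_\Gamma)
\]
is of class $C^k$ with $\partial_t^jR(0)=0$ for $j\le k$.

For Theorem \ref{thm:local}, fix a small $C^3$ ball around $\eta_0$. Choose $T_1>0$ so that $\eta^a(t)$ stays in the concentric ball of half the radius for $t\le T_1$, and work in Case L on $[0,T_1]$. Put $\tilde R=\chi(t/\tau)R$. Taylor's formula gives
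\[
\|\tilde R\|_{C^{k-1}}\lesssim\tau .
\]

For Theorem \ref{thm:global}, work in Case G and put $\tilde R=R$. Since $(\id,0)$ is an equilibrium, both $\|U^a\|_{k-2}$ and $\|\tilde R\|_{k-2}$ tend to zero with $\epsilon$.

\emph{Step 2: Iteration.} Approximate $U^a$ by states $U^a_i$, and $\tilde R$ by elements $\tilde R_i\in\cY$, in the norm $\|\cdot\|_{k-2}$. For the first, smooth each Taylor coefficient while keeping its boundary value on $\Gamma_0$. For the second, extend by zero to $t<0$, shift forward in time and mollify. On a small ball $\{\|\Xi\|_{3d}\le\delta_0\}\subset\cX$, consider the maps
\[
\Psi_i(\Xi)=\cP(U^a_i+\Xi)-\cP(U^a_i)+\tilde R_i\in\cY .
\]
They satisfy hypotheses \eqref{NM1} and \eqref{NM2} by the Moser estimates, and \eqref{NM3} by Theorem \ref{thm:linear}. The constants $C_n$ with $n\le n_1$ involve only $\|U_i^a\|_{n_1+d}$ and $\|\tilde R_i\|_{n_1}$. They are therefore uniform in $i$ and in small $\tau$ or $\epsilon$.

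If $\tau$ or $\epsilon$ is small, then so is $\|\Psi_i(0)\|_{2d}=\|\tilde R_i\|_{2d}$. Lemma \ref{lem:NM} gives zeros $\Xi_i$ of $\Psi_i$, with $\|\Xi_i\|_{3d}$ as small as we wish.

A subsequence converges weakly in this norm, and locally uniformly in $C^m$, to some $\Xi$. Then $U=U^a+\Xi$ takes the initial data and satisfies
\[
\cP(U)=\cP(U^a)-\tilde R .
\]
The right side equals $(f,0,f_\Gamma)$ for $t\le T:=\min(T_1,\tau/2)$ in the local case, and for all $t$ in the global case. Each $\eta(t)$ is admissible, so Proposition \ref{prop:unique} gives uniqueness.

\emph{Step 3: Conclusion of Theorem \ref{thm:local}.} The choices of $T_1$ and $\tau$, and the bound in $C^{m+1}$, are uniform for data in a $C^K$ neighborhood. Continuous dependence in $C^m$ follows by compactness and uniqueness.

If the data are smooth and compatible to all orders, Borel's lemma gives a smooth $U^a$ with flat residual. No approximation is then needed in Step 2, and the zero given by Lemma \ref{lem:NM} is smooth.

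\emph{Step 4: Conclusion of Theorem \ref{thm:global}.} The smallness of $\|\Xi\|_{3d}$ and the Sobolev embedding give the stated bound on $\dot\eta$ and $q$. Integrating $\dot\eta$ in time gives the limit $\eta_\infty$ and the remaining bounds.

On $\Gamma$, the map $\eta_\infty-\id$ is a constant vector, since this closed linear condition in the definition of $\cX$ passes to weak limits. The vertical component of that vector is the change in the volume of the layer. It vanishes because $J=1$.
\end{proof}

\appendix

\section{Intermediate results}\label{app:A}

\subsection{The second variation in Piola variables}

\begin{lemma}\label{lem:structure}
Let $\eta$ be an orientation preserving embedding, and let $P=F/J$.
\begin{enumerate}
\item We have $P^{-1}=A^T$ and $A:\nabla(Py)=\dv y$. On $\Gamma$ we have $\nu\cdot Py=|AN|^{-1}\,y\cdot N$.
\item There is a symmetric matrix $\mathsf K$, which is a smooth function of $x$ and of the derivatives of $\eta$ of orders one to three, such that
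\[
\delta_\eta^2\W(Py,Pz)=\int_\Gamma\mathsf K\,\cJ y\cdot\cJ z .
\]
\item Admissibility is equivalent to the second inequality in \eqref{coercive}. It is an open condition in $C^3$, with locally uniform constants.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from $A^TF=JI$, $\dv A=0$ and $AN=|AN|\nu$.

For the second item, write $\nabla$ for $\nabla_\Gamma$, and let primes denote variations with respect to $\eta$. Since $b=\nu\cdot\nabla^2\eta$, we have
\begin{align*}
g'[\xi]&=2\sym(\nabla\eta\cdot\nabla\xi),& g''[\xi,\zeta]&=2\sym(\nabla\xi\cdot\nabla\zeta),\\
\nu'[\xi]&=-g^{\alpha\beta}(\nu\cdot\nabla_\alpha\xi)\nabla_\beta\eta,& b'[\xi]&=\nu\cdot\nabla^2\xi+\nu'[\xi]\cdot\nabla^2\eta,
\end{align*}
and
\[
b''[\xi,\zeta]=\nu'[\zeta]\cdot\nabla^2\xi+\nu'[\xi]\cdot\nabla^2\zeta+\nu''[\xi,\zeta]\cdot\nabla^2\eta .
\]
Here $\nu''[\xi,\zeta]$ is bilinear in $(\nabla\xi,\nabla\zeta)$. With $\mathsf M=\partial_bW$, the second variation is
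\begin{equation}\label{second}
\delta_\eta^2\W(\xi,\zeta)=\int_\Gamma D^2_{(g,b)}W\big[(g'[\xi],b'[\xi]),(g'[\zeta],b'[\zeta])\big]+\partial_gW:g''+\mathsf M:b'' .
\end{equation}

Set $\phi=\nu\cdot\xi$. Then
\[
\nu\cdot\nabla\xi=\nabla\phi-\xi\cdot\nabla\nu,\qquad\nu\cdot\nabla^2\xi=\nabla^2\phi-2\sym(\nabla\nu\cdot\nabla\xi)-\xi\cdot\nabla^2\nu .
\]
Hence $g'[\xi]$, $b'[\xi]$, $\nu'[\xi]$ and $\nabla(\nu'[\xi])$ are pointwise linear in $(\xi,\nabla\xi,\nabla^2\phi)$.

The only terms in \eqref{second} that contain second derivatives of tangential components are the first two terms of $b''$. Since $\Gamma$ has no boundary,
\[
\int_\Gamma\mathsf M^{\alpha\beta}\,\nu'[\zeta]\cdot\nabla_\alpha\nabla_\beta\xi=-\int_\Gamma\nabla_\alpha\big(\mathsf M^{\alpha\beta}\nu'[\zeta]\big)\cdot\nabla_\beta\xi,
\]
and likewise with $\xi$ and $\zeta$ exchanged. So \eqref{second} is the integral of a bilinear expression in $(\xi,\nabla\xi,\nabla^2(\nu\cdot\xi))$ and $(\zeta,\nabla\zeta,\nabla^2(\nu\cdot\zeta))$.

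If $\xi=Py$, the first item shows that $(\xi,\nabla\xi,\nabla^2\phi)$ is pointwise linear in $\cJ y$. All the coefficients involve at most three derivatives of $\eta$. Symmetrizing gives $\mathsf K$.

Finally, $\|y\|_\V$ is equivalent to $\|\xi\|_{H^1(\Gamma)}+\|\xi\cdot\nu\|_{H^2(\Gamma)}$, and $\mathsf K\in L^\infty$ depends continuously on $\eta\in C^3$. This proves the third item.
\end{proof}

\subsection{Relaxed configurations}

In the periodic layer, $AN\,dS=\partial_1\eta\times\partial_2\eta\,dx_1\,dx_2$, where $\eta|_\Gamma$ is parametrized by $(x_1,x_2)$. Since displacements are periodic, this integrates to $e_3$. Therefore, for every constant vector $a$,
\begin{equation}\label{flux}
\int_\Gamma P^{-1}a\cdot N=a\cdot\int_\Gamma AN=a_3 .
\end{equation}

\begin{lemma}\label{lem:relaxed}
A relaxed configuration is admissible and satisfies $\delta\W=0$. If $\Omega$ is a periodic layer and $\id$ is relaxed, then \eqref{coerciveG} holds for all $\eta$ in a $C^3$ neighborhood of $\id$.
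\end{lemma}

\begin{proof}
At a relaxed configuration the first variation vanishes, and so do the last two terms of \eqref{second}. Thus
\[
\delta^2_\eta\W(\xi,\xi)\ge c\big(\|g'[\xi]\|_{L^2}^2+\|b'[\xi]\|_{L^2}^2\big).
\]
We use two facts from \cite[Section 2.6]{Ci}. The first is Korn's inequality on a surface, which after a partition of unity and interpolation reads
\[
\|\xi\|_{H^1}+\|\xi\cdot\nu\|_{H^2}\lesssim\|g'[\xi]\|_{L^2}+\|b'[\xi]\|_{L^2}+\|\xi\|_{L^2}.
\]
This proves admissibility. The second is that $g'[\xi]=b'[\xi]=0$ on a connected surface forces $\xi=a+a'\times\eta$ for constant vectors $a,a'$.

In the periodic layer, periodicity gives $a'\times e_1=a'\times e_2=0$, so $a'=0$. The kernel at $\id$ therefore consists of the constants. Let $h_0(y)$ be the horizontal part of the mean of $y$ over $\Gamma$. The usual compactness argument gives
\[
\|y\|_\V^2\lesssim\delta^2_{\id}\W(y,y)+|h_0(y)|^2+\Big|\int_\Gamma y\cdot N\Big|^2 .
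\]

Now let $y\in V_0$ and let $\eta$ be close to $\id$. The flux of $\hat y$ vanishes, by the divergence theorem and \eqref{flux}. The horizontal mean of $P\hat y$ vanishes by construction, so
\[
|h_0(\hat y)|\lesssim\|\eta-\id\|_{C^3}\|\hat y\|_\V .
\]
By Lemma \ref{lem:structure}, the form $\fk-\delta^2_{\id}\W$ has norm $\lesssim\|\eta-\id\|_{C^3}$ on $\V$. This proves \eqref{coerciveG}.
\end{proof}

\section{Generic tools}\label{app:B}

\subsection{Lifting of boundary data}\label{sec:lift}

Suppose that $\int_\Omega\phi=\int_\Gamma\psi\cdot N$. Let $\cR(\phi,\psi)$ be the velocity in the stationary Stokes problem with zero force, divergence $\phi$, and boundary values $\psi$ on $\Gamma$ and $0$ on $\Gamma_0$. This is a linear operator independent of time, and for integers $s\ge0$ it satisfies \cite[Chapter IV]{Ga}
\[
\|\cR(\phi,\psi)\|_{H^{s+1}(\Omega)}\lesssim\|\phi\|_{H^s(\Omega)}+\|\psi\|_{H^{s+1/2}(\Gamma)}.
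\]
In particular, $\phi\mapsto\cR\big(\phi,|\Gamma|^{-1}N\int_\Omega\phi\big)$ is a bounded right inverse of $\dv:V\to L^2(\Omega)$.

\subsection{Smoothing operators}

There are linear maps $S_\theta:\cX\to\cX$, $\theta\ge1$, such that for $n\ge n'$,
\begin{equation}\label{smoothing}
\|S_\theta\Xi\|_n\lesssim\theta^{n-n'}\|\Xi\|_{n'},\qquad\|\Xi-S_\theta\Xi\|_{n'}\lesssim\theta^{n'-n}\|\Xi\|_n .
\end{equation}
To construct them, extend $e^{\lambda t}(\dot\xi,\pi)$ to the whole space by a Seeley operator, using zero for $t<0$, and apply a Fourier cutoff at frequency $\theta$. Then restore the constraints in three steps.
\begin{enumerate}
\item Subtract the Seeley extension of the restriction to $t<0$. This restores flatness.
\item From $\dot\xi$, subtract at each time the harmonic function with boundary values $\dot\xi$ on $\Gamma_0$ and $0$ on $\Gamma$.
\item In Case G, subtract from $\dot\xi$ the product of a fixed function in $C_c^\infty(0,\infty)$ of integral one with a harmonic function. The latter vanishes on $\Gamma_0$, and on $\Gamma$ it equals $\int_0^\infty\dot\xi\,dt$ minus its mean.
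\end{enumerate}
Each step is bounded in every norm $\|\cdot\|_n$, because these norms contain at least one spatial derivative. Each step also fixes the elements of $\cX$. Thus \eqref{smoothing} is inherited from the Fourier cutoff.

\subsection{The Nash--Moser iteration}

The following lemma and its proof are due to Saint Raymond \cite{SR}. We include the argument because we need it on $\cX$ and need to know what the threshold depends on.

\begin{lemma}\label{lem:NM}
Let $\Psi:\{\Xi\in\cX:\|\Xi\|_{3d}\le\delta_0\}\to\cY$ be twice differentiable, with $\delta_0\le1$ and with $D\Psi(\Xi)$ invertible. Suppose that for all $n\ge d$,
\begin{gather}
\|\Psi(\Xi)\|_n\le C_n(1+\|\Xi\|_{n+d}),\label{NM1}\\
\|D\Psi(\Xi)H\|_{2d}\le C_0\|H\|_{3d},\qquad\|D^2\Psi(\Xi)(H,H)\|_{2d}\le C_0\|H\|_{3d}^2,\label{NM2}\\
\|D\Psi(\Xi)^{-1}\ff\|_n\le C_n\big(\|\ff\|_{n+d}+\|\Xi\|_{n+d}\|\ff\|_{2d}\big).\label{NM3}
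\end{gather}
There is $n_1=n_1(d)$ with the following property. For every $\delta\in(0,\delta_0]$ there is $\epsilon_1>0$, depending on $\Psi$ only through the $C_n$ with $n\le n_1$, such that $\|\Psi(0)\|_{2d}\le\epsilon_1$ implies that $\Psi$ has a zero $\Xi\in\cX$ with $\|\Xi\|_{3d}\le\delta$.
\end{lemma}

\begin{proof}
Set $n_*=d+(2d+3)(8d+8)$ and $n_1=n_*+d$. Take $\theta_0$ large and $\epsilon_1=\theta_0^{-4}$. Starting from $\Xi_0=0$, define
\[
H_i=-D\Psi(\Xi_i)^{-1}\Psi(\Xi_i),\qquad\Xi_{i+1}=\Xi_i+S_{\theta_i}H_i,\qquad\theta_{i+1}=\theta_i^{5/4}.
\]
We show by induction that
\[
\|\Xi_i\|_{3d}\le\delta,\qquad\|\Psi(\Xi_i)\|_{2d}\le\theta_i^{-4}.
\]

These bounds, with \eqref{NM1} and \eqref{NM3}, give $\|H_i\|_d\lesssim\theta_i^{-4}$. They also give
\[
\|H_i\|_n\lesssim B_{i,n}:=1+\|\Xi_i\|_{n+2d}.
\]
By \eqref{smoothing}, $B_{i+1,n}\le C_n'\theta_i^{2d}B_{i,n}$. If $\theta_0\ge C_{n_*}'$, it follows inductively that $B_{i,n_*}\le\theta_i^{8d+4}$. Interpolating between the indices $d$ and $n_*$ gives
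\[
\|H_i\|_{3d+3}\lesssim\theta_i^{-3}.
\]

Hence $\|\Xi_{i+1}\|_{3d}\lesssim\sum_{i'\le i}\theta_{i'}^{-3}\lesssim\theta_0^{-3}$, which is at most $\delta$ for large $\theta_0$. By Taylor's formula and \eqref{NM2},
\[
\|\Psi(\Xi_{i+1})\|_{2d}\lesssim\|H_i-S_{\theta_i}H_i\|_{3d}+\|S_{\theta_i}H_i\|_{3d}^2\lesssim\theta_i^{-6}.
\]
For large $\theta_0$ this is at most $\theta_i^{-5}=\theta_{i+1}^{-4}$, which closes the induction. Only the constants $C_n$ with $n\le n_1$ have been used.

For an arbitrary $n$ we have $\theta_i\ge C_n'$ for all large $i$, so $B_{i,n}\le C_n''\theta_i^{8d+4}$. Interpolating between $d$ and a sufficiently large $n$ gives $\|H_i\|_s\le C_s'''\theta_i^{-1}$ for every $s$. Thus $\Xi_i$ converges in every norm, and its limit is a zero of $\Psi$ in $\cX$.
\end{proof}

\end{document}
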